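\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\oh}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Prim}{\operatorname{Prim}}

\title{Semiprojectivity and Weak Semiprojectivity for Non-simple Purely Infinite $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

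\begin{document}

\begin{abstract}
We characterize semiprojectivity and weak semiprojectivity for all separable, nuclear, $\oh_\infty$-stable $C^*$-algebras, assuming neither simplicity nor the universal coefficient theorem. Such an algebra is semiprojective if and only if it has finitely many ideals and its simple subquotients are $KK$-semiprojective. It is weakly semiprojective if and only if it has the ideal property and satisfies a lifting condition in ideal-related $KK$-theory. When all ideals satisfy the universal coefficient theorem, the results extend to $\cZ$-stable algebras.
\end{abstract}

\maketitle

\section*{Introduction}

Semiprojectivity came into operator algebras through the shape theories of Effros and Kaminker \cite{EK} and Blackadar \cite{Bl1}. In Blackadar's form it requires that a homomorphism into a limit of quotients lift to a finite stage. Loring's weak semiprojectivity \cite{Lo} requires only approximate lifts, and expresses the stability of relations under small perturbations.

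Both properties have been studied in depth for Kirchberg algebras. Building on Neub\"user's work \cite{Ne}, Spielberg \cite{Sp1} showed that a Kirchberg algebra satisfying the universal coefficient theorem (UCT) is weakly semiprojective exactly when its $K$-groups are direct sums of cyclic groups. Lin \cite{Li} obtained this independently. Dadarlat \cite{Da} called a separable algebra $D$ \emph{$KK$-semiprojective} if $KK(D,-)$ commutes with sequential inductive limits. After partial results in \cite{Bl2,Sz,Sp2}, Enders \cite{En} proved that a Kirchberg algebra is semiprojective exactly when it is $KK$-semiprojective. Under the UCT this means that its $K$-theory is finitely generated, as Blackadar had conjectured. Outside the simple case, the closest result we know is the determination of the semiprojective unital graph algebras by Eilers and Katsura \cite{EiK}.

Here we settle both questions for the whole class $\N$ of separable, nuclear, $\oh_\infty$-stable $C^*$-algebras, which is the class covered by Kirchberg's non-simple classification \cite{Ki,Ga3}. An algebra in $\N$ is semiprojective if and only if it has finitely many ideals and its simple subquotients are $KK$-semiprojective (Theorem \ref{thm:sp}). It is weakly semiprojective if and only if it has the ideal property and, over certain finite lattices of ideals, its $KK$-classes into inductive limits lift to the discrete mapping telescope (Theorem \ref{thm:wsp}). These theorems assume nothing about units, stability or the UCT. Thus the second one also removes the UCT from the theorem of Spielberg and Lin, at the price of replacing $K$-theory by $KK$-theory.

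With the UCT, the lifting condition says that the algebra is a summand, in ideal-related $KK$-theory, of a direct sum of algebras with finitely generated $K$-theory. This is the non-simple form of being a direct sum of cyclic groups. It cannot be read off from the $K$-groups of the subquotients alone (Example \ref{ex}). We also show that a weakly semiprojective, nuclear, $\cZ$-stable algebra whose ideals satisfy the UCT must belong to $\N$. We do not know whether the UCT is needed in that statement, or whether every weakly semiprojective Kirchberg algebra satisfies it.

Our main tools are the existence and uniqueness theorems of Kirchberg and Gabe. For exact lifts we follow the plan of Enders: realize a lifted $KK$-class by a homomorphism, and then lift an asymptotic unitary equivalence. His lifting theorem rests on a bound for the lengths of unitary paths, which Lemma \ref{lem:asym} shows to be unnecessary. That lemma and Proposition \ref{prop:qd} use the construction of Connes and Higson \cite{CH}; related uses of quasicentral approximate units appear in \cite{PW,Sh}. Proposition \ref{prop:qd} also uses a $2\times2$ patching argument like that of \cite{TWW}. The absorption of errors in Section 3 is in the spirit of Blackadar's treatment of $\oh_\infty$ in \cite{Bl2}.

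Section 1 finds the obstructions in the ideal lattice, and Section 2 those in $KK$-theory. Section 3 contains the lifting lemmas, and Section 4 the two main theorems. Section 5 treats algebras satisfying the UCT.

\section{Quasidiagonal Subquotients}

Homomorphisms are $*$-homomorphisms, ideals are closed and two-sided, and $\gen S$ is the ideal generated by $S$. We write $\cI(A)$ for the ideal lattice of $A$, and $A^+$ for $A$ with a new unit adjoined. The algebra $D_\infty=\ell^\infty(D)/c_0(D)$ contains $D$ as the constant sequences. An ideal of a separable algebra is \emph{compact} if its primitive ideal space is compact. Equivalently, it is not the closure of the union of an increasing sequence of strictly smaller ideals.

\begin{definition}
A \emph{lifting problem} for a separable $C^*$-algebra $A$ consists of a separable $C^*$-algebra $E$, ideals $J_1\subseteq J_2\subseteq\cdots$ of $E$, and an identification $E/\overline{\bigcup_nJ_n}=A$. We put $E_n=E/J_n$, and write $\pi$ for each quotient map $E_n\to A$ and for its amplifications.

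An endomorphism $\alpha$ of $A$ is \emph{semiprojective} if in every lifting problem $\alpha=\pi\psi$ for some $n$ and some homomorphism $\psi:A\to E_n$. The algebra $A$ is \emph{semiprojective} if $\id_A$ is. It is \emph{weakly semiprojective} if in every lifting problem $\id_A$ is a point-norm limit of such maps $\pi\psi$.
\end{definition}

The usual definitions ask for lifts of an arbitrary homomorphism from $A$ to a limit of quotients. They reduce to these on passing to a pullback and then to a separable subalgebra.

By \cite[Theorem 3.1]{EL}, every homomorphism from a weakly semiprojective algebra to a quotient $\prod B_n/\bigoplus B_n$ lifts to $\prod B_n$. If $(B_n)$ is an inductive system, its limit $B$ sits in $\prod B_n/\bigoplus B_n$. The preimage $\widehat B\subseteq\prod B_n$ of $B$ is the \emph{discrete telescope}, and we write $\lambda:\widehat B\to B$ for the quotient map. The algebra $\widehat B$ is the inductive limit of the algebras $B_1\oplus\dots\oplus B_n$. It is the closed span of the ranges of the homomorphisms
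\[
\sigma_n:B_n\to\widehat B,\qquad \sigma_n(b)=(0,\dots,0,b,b_{n+1},b_{n+2},\dots),
\]
where $b_m$ is the image of $b$ in $B_m$.

Every separable $A$ is the limit of a system with semiprojective connecting maps \cite[Theorem 4.3]{Bl1}. If $A$ is weakly semiprojective, we can lift $\id_A$ to the telescope of that system. Hence
\begin{equation}\label{eq:alpha}
\text{there are semiprojective endomorphisms $\alpha_k$ with $\alpha_k\to\id_A$ pointwise.}
\end{equation}

\begin{lemma}\label{lem:theta}
Let $J$ be an ideal of a separable $C^*$-algebra $B$. There is a homomorphism $\Theta:C([0,1],B)\to B_\infty$ such that
\begin{enumerate}
\item[(a)] $\Theta(b)=b$ for constant functions $b$;
\item[(b)] $\Theta(f)=f(1)$ for $f\in C([0,1],J)$;
\item[(c)] the image of $\Theta(f)$ in $(B/J)_\infty$ is $f(0)+J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(h_k)$ be an approximate unit of $J$ that is quasicentral in $B$. For $g\in C[0,1]$ the sequence $(g(h_k))$ asymptotically commutes with $B$. So $\Theta(g\otimes b)=(g(h_k)b)_k$ defines a homomorphism. The three properties are immediate on elementary tensors.
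\end{proof}

It is well known that a nonzero, quasidiagonal, weakly semiprojective algebra has a nonzero finite-dimensional representation. We need a version for subquotients. An algebra is \emph{elementary} if it is isomorphic to the compact operators on a nonzero Hilbert space.

\begin{proposition}\label{prop:qd}
Let $A$ be separable, nuclear and weakly semiprojective. If $A$ has a nonzero quasidiagonal subquotient, then it has an elementary subquotient.
\end{proposition}

\begin{proof}
Let $I\ne0$ be a quasidiagonal ideal of a quotient $A'$ of $A$. Put
\[
R=C([0,1],A')/C_0([0,1),I).
\]
Let $R_1$ and $R_0$ be the images in $R$ of $C_0((0,1],A')$ and $C_0([0,1),A')$, and let $S=R_0\cap R_1$. The constant functions embed $I$ in $R_1$, and $IR_0=0$.

By Lemma \ref{lem:theta}, $\Theta$ induces a homomorphism $R_1\to I_\infty$ that is the inclusion on $I$. Lift it to a sequence of completely positive contractions $R_1\to I$ by the Choi--Effros theorem, and compose with sufficiently good quasidiagonal approximations of $I$. We get asymptotically multiplicative completely positive contractions $\chi_k:R_1\to M_{n_k}$ with $\|\chi_k(i)\|\to\|i\|$ for $i\in I$.

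Dilate $\chi_k|_S$ to a representation $\rho_k$ of $S$ on a Hilbert space containing $\C^{n_k}$. Since the $\chi_k$ are asymptotically multiplicative, $\rho_k(s)$ is asymptotically block diagonal, with $\chi_k(s)$ as one block. Let $\tau_k$ be the countably infinite multiple of $\rho_k$, acting on $H_k$. Shifting the copies of $\C^{n_k}$ gives unitaries $u_k:H_k\to\C^{n_k}\oplus H_k$ with
\[
\|u_k\tau_k(s)u_k^*-\chi_k(s)\oplus\tau_k(s)\|\to0\qquad(s\in S).
\]
Extend $\tau_k$ to $R$ through the map $R\to M(S)$, letting it vanish on $(\tau_k(S)H_k)^\perp$. Then $\tau_k(I)=0$.

Put $B_k=B(\C^{n_k}\oplus H_k)$. The sequences $\chi_k\oplus\tau_k$ and $\Ad u_k\circ\tau_k$ define homomorphisms $\Psi_1$ on $R_1$ and $\Psi_0$ on $R_0$, with values in $\prod B_k/\bigoplus B_k$. They agree on $S$. Applied entrywise, they therefore give a homomorphism on the subalgebra $\left(\begin{smallmatrix}R_1&S\\S&R_0\end{smallmatrix}\right)$ of $M_2(R)$. Compose it with the homomorphism
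\[
a\longmapsto\begin{pmatrix}t&\sqrt{t-t^2}\\ \sqrt{t-t^2}&1-t\end{pmatrix}\otimes a
\]
from $A'$ to that subalgebra. The result is a homomorphism $A'\to\prod M_2(B_k)/\bigoplus M_2(B_k)$ that sends $i\in I$ to the class of $(\chi_k(i)\oplus0)_k$.

Lift its composition with $A\to A'$ to homomorphisms $\theta_k:A\to M_2(B_k)$. If $a\in A$ lifts a nonzero $i\in I$, then $\|\theta_k(a)\|\to\|i\|$, while the essential norm of $\theta_k(a)$ tends to $0$. So for large $k$ the algebra $\theta_k(A)$ contains a nonzero compact operator, and hence an elementary ideal.
\end{proof}

\begin{proposition}\label{prop:ideals}
Let $A$ be separable, nuclear and weakly semiprojective, with no elementary subquotient.
\begin{enumerate}
\item[(a)] Every ideal of $A$ is the closure of the union of the compact ideals it contains.
\item[(b)] If $\alpha$ is a semiprojective endomorphism of $A$, then $\{\alpha^{-1}(K):K\in\cI(A)\}$ is finite, and $\gen{\alpha(I)}$ is compact for every ideal $I$.
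\item[(c)] If every ideal of $A$ satisfies the UCT, then every lower semicontinuous trace on $A$ takes only the values $0$ and $\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:qd}, $A$ has no nonzero quasidiagonal subquotient.

(a) Let $I_0$ be the closure of the directed union of the compact ideals in $I$. Suppose that $K/I_0$ is a compact ideal of $I/I_0$. Choose a strictly positive $a\in K$, and put $K_\epsilon=\gen{(a-\epsilon)_+}$. Then $K=I_0+K_\epsilon$ for some $\epsilon>0$. So there is a compact $V\subseteq I$ with $(a-\epsilon/2)_+\in V+K_\epsilon$. An increasing sequence of ideals with dense union in $V+K_\epsilon$ eventually contains $V$, and eventually contains $(a-\epsilon)_+$. Thus $V+K_\epsilon$ is compact, and $K=I_0$.

Hence $\Prim(I/I_0)$ has no nonempty compact open subset. A separable exact algebra with this property is quasidiagonal \cite{Ga2}, so $I=I_0$.

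(b) First, homotopic homomorphisms out of $A$ have the same kernel. Indeed, if $\phi:A\to C([0,1],D)$ is a homotopy, then $\phi(\ker\phi_0)$ is a subquotient of $A$ contained in a cone. It is quasidiagonal by \cite{Vo}, hence zero.

Give $T=\cI(A)$ the weakest topology making the functions $K\mapsto\|a+K\|$ continuous. It is compact and metrizable, since pointwise limits of $C^*$-seminorms are $C^*$-seminorms. Consider the map
\[
\cI(A)\to\cI(C(T,\oh_2)),\qquad I\mapsto C_0(\{K:I\not\subseteq K\},\oh_2).
\]
It preserves suprema. It also preserves compact containment: if $I$ is compactly contained in $I'$, then $I\subseteq\gen{(a-\epsilon)_+}$ for some $a\in I'_+$ and $\epsilon>0$, and the compact set $\{K:\|a+K\|\ge\epsilon\}$ lies between the two open sets in question. By \cite[Theorem 6.1]{Ga1}, any such map from the ideals of a separable exact algebra to those of an algebra in $\N$ is induced by a homomorphism. So there is $\Phi:A\to C(T,\oh_2)$ with $\ker\Phi_K=K$ for all $K\in T$.

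Let $K_k\to K$ in $T$, and let $Y=\{0\}\cup\{1/k:k\ge1\}$. The maps $\Phi_{K_k}$ and $\Phi_K$ define a homomorphism from $A$ to $C(Y,\oh_2)$, which is the limit of the quotients $C(Y\cup[0,1/n],\oh_2)$. Its composition with $\alpha$ lifts to a finite stage. So for large $k$ the maps $\Phi_{K_k}\alpha$ and $\Phi_K\alpha$ are homotopic, and $\alpha^{-1}(K_k)=\alpha^{-1}(K)$. Thus $K\mapsto\alpha^{-1}(K)$ is locally constant on $T$, and has finite range.

If the $K_k$ increase and have dense union in $K=\gen{\alpha(I)}$, then $K_k\to K$. So $I\subseteq\alpha^{-1}(K_k)$ for large $k$, and $K$ is compact.

(c) Suppose that $0<\tau(a)<\infty$, and let $K$ be the null ideal of $\tau$. For small $\epsilon$, the hereditary subalgebra $H$ of $A/K$ generated by the image of $(a-\epsilon)_+$ is nonzero and has a faithful bounded trace. It is stably isomorphic to a subquotient $I/K$, so it satisfies the UCT. By \cite[Theorem A]{TWW}, $H$ is quasidiagonal. Then so is $I/K\subseteq H\otimes\K$, a contradiction.
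\end{proof}

\begin{corollary}\label{cor:Z}
Let $A$ be separable, nuclear, $\cZ$-stable and weakly semiprojective. If every ideal of $A$ satisfies the UCT, then $A\in\N$.
\end{corollary}

\begin{proof}
Subquotients of $A$ are $\cZ$-stable, so they are not elementary. Hence $A$ is traceless by Proposition \ref{prop:ideals}(c). A separable, nuclear, traceless, $\cZ$-stable algebra is $\oh_\infty$-stable \cite[Theorem 5.2]{Ro2}.
\end{proof}

\section{Ideal-Related $KK$-Theory}

From now on $A\in\N$, unless we say otherwise. Then $A$ has no elementary subquotients, and $A$ and $A\otimes\K$ are purely infinite. So their nonzero projections are properly infinite, and a projection in $\gen c$, for $c\ge0$, is equivalent to a projection in the hereditary subalgebra generated by $c$ \cite{KR}. An ideal of $A$ is compact if and only if it is generated by one projection \cite[Proposition 2.7]{PR}. The conclusion of Proposition \ref{prop:ideals}(a) therefore says that $A$ has the \emph{ideal property}: every ideal is generated by projections. Since $\oh_2$ embeds in $\oh_\infty$, we also have the following fact.
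\begin{equation}\label{eq:o2}
\begin{gathered}
\text{If $c\in A_+$ and $K\subseteq\gen c$ is a compact ideal, then}\\
\text{there is a homomorphism $\gamma:\oh_2\to\overline{cAc}$ with $\gen{\gamma(1)}=K$.}
\end{gathered}
\end{equation}

Let $L$ be a finite sublattice of $\cI(A)$ containing $0$ and $A$. In Lemma \ref{lem:small} only, we also allow $L=\cI(A)$.

\begin{definition}
An \emph{$L$-algebra} is a separable $C^*$-algebra $B$ with a map $I\mapsto B(I)$ from $L$ to $\cI(B)$ that preserves suprema (so $B(0)=0$). A homomorphism of $L$-algebras is \emph{equivariant} if it respects these ideals. We regard $A$ as an $L$-algebra with $A(I)=I$. For $a\in A$, let $I_a$ be the smallest member of $L$ containing $a$. A homomorphism $\phi:A\to B$ is \emph{full} if $\gen{\phi(a)}=B(I_a)$ for all $a\in A$.
\end{definition}

The lattice $L$ is the topology of a $T_0$-space $X$, and we write $KK_L$ for the theory $KK(X)$ of \cite{Ki,Ga3}. Every homomorphism out of $A$ is nuclear and strongly $\oh_\infty$-stable in the sense of \cite{Ga3}. The existence and uniqueness theorems therefore take the following form. Part (a) is \cite[Proposition 14.1]{Ga3}, the general version of Theorem E of that paper, and part (b) is \cite[Theorem F]{Ga3}.

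\begin{theorem}[Kirchberg, Gabe]\label{thm:gabe}
Let $B$ be an $L$-algebra.
\begin{enumerate}
\item[(a)] If there is a full homomorphism $A\to B$, then every element of $KK_L(A,B)$ is the class of a full homomorphism.
\item[(b)] If full homomorphisms $\phi,\psi:A\to B$ have the same class, there is a norm-continuous path of contractions $v_t\in M(B)$ with $v_t^*\phi(a)v_t\to\psi(a)$ and $v_t\psi(a)v_t^*\to\phi(a)$ for all $a\in A$. If $B$ is stable, the $v_t$ can be chosen unitary.
\end{enumerate}
\end{theorem}

For finite $L$ we identify $X$ with the set of nonzero join-irreducible members of $L$. Each $I\in L$ is the sum of the $x\in X$ that it contains. By distributivity, each $x\in X$ has a largest $x^\perp\in L$ not containing it. Let $\oh_2^X$ be the direct sum of copies of $\oh_2$ indexed by $X$, with units $1_x$.

\begin{lemma}\label{lem:seed}
There is a homomorphism $\kappa:A\to\oh_2^X$, factoring through the map $a\mapsto a\otimes1\in A\otimes\oh_2$, with the following property. If $B$ is an $L$-algebra and $\gamma:\oh_2^X\to B$ satisfies $B(I)=\gen{\gamma(1_x):x\subseteq I}$ for all $I\in L$, then $\gamma\kappa$ is full and has class $0$.
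\end{lemma}

\begin{proof}
Embed $(A/x^\perp)\otimes\oh_2$ in $\oh_2$ by \cite{KP}, and let $\kappa_x:A\to\oh_2$ be the induced map. Then $\kappa_x(a)\ne0$ if and only if $x\subseteq I_a$. So for $\kappa=\bigoplus_x\kappa_x$ the map $\gamma\kappa$ is full. It factors equivariantly through $A\otimes\oh_2$, which is $KK_L$-equivalent to $0$ because $\oh_2$ is $KK$-equivalent to $0$.
\end{proof}

We do not require $I\mapsto B(I)$ to preserve intersections, because lifted ideals need not do so. An $L$-algebra $C$ that does preserve them, and has $C(A)=C$, is a \emph{$C^*$-algebra over $X$} in the sense of Meyer and Nest \cite{MN}. Its \emph{fibres} are the algebras $C_x=C(x)/C(x\cap x^\perp)$.

As in \cite[Section 2]{MN}, general $L$-algebras are $C^*$-algebras over a larger finite space. Let $Z$ be the set of subsets of $L$, and call a family of subsets open if it is closed under taking supersets. Map $\Prim B$ to $Z$ by $\mathfrak p\mapsto\{I:B(I)\not\subseteq\mathfrak p\}$. The smallest neighbourhood of $z\in Z$ then corresponds to the ideal $\bigcap_{I\in z}B(I)$. Equivariance of a homomorphism or a Kasparov module passes to sums and intersections of ideals, so $KK_L$ agrees with $KK(Z)$. In particular, by \cite{MN}, $KK_L$ is stable and split exact, has exterior products, has six-term sequences for semi-split extensions, and turns countable direct sums in the first variable into products.

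Inductive systems of $L$-algebras are to have equivariant connecting maps. We let $B(I)$ be the limit of the $B_n(I)$, and $\widehat B(I)=\widehat B\cap\prod B_n(I)$ their telescope.

\begin{lemma}\label{lem:cont}
Let $C$ be a separable nuclear $C^*$-algebra over $X$ with $KK$-semiprojective fibres. Then $KK_L(C,-)$ commutes with sequential inductive limits of $L$-algebras.
\end{lemma}

\begin{proof}
For an algebra $D$, let $i_xD$ be $D$ with $(i_xD)(I)=D$ if $x\subseteq I$, and $(i_xD)(I)=0$ otherwise. Over $Z$ it is concentrated at the point $\{I:x\subseteq I\}$. So \cite[Proposition 3.13]{MN} gives
\[
KK_L(i_xD,B)\cong KK(D,B(x)).
\]
This proves the lemma for $i_xC_x$, in both degrees. A maximal chain in $L$ filters $C$ with successive quotients $i_xC_x$. The resulting extensions are semi-split, since nuclear extensions over a finite space are \cite[Proposition 4.3]{MN}. Now apply the five lemma.
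\end{proof}

\begin{definition}\label{def:P}
The algebra $A$ has \emph{Property $P_L$} if
\[
\lambda_*:KK_L(A,\widehat B)\to KK_L(A,B)
\]
is surjective for every inductive system $(B_n)$ of $L$-algebras with limit $B$.

An ideal of $A$ is \emph{rigid} if it equals $M\cap A$ for a compact ideal $M$ of $A^+$. Let $\cL(A)$ be the lattice generated by the rigid ideals. A finite sublattice of $\cL(A)$ containing $0$ and $A$ is called \emph{admissible}.
\end{definition}

Compact ideals of $A$ are rigid, and so is $A$. If $M\not\subseteq A$, then $A/(M\cap A)\cong A^+/M$ is unital or zero. It follows that a unital or stable $A$ has no other rigid ideals. If $A$ has finitely many ideals, then $\cL(A)=\cI(A)$.

\begin{proposition}\label{prop:nec}
If $A\in\N$ is weakly semiprojective, then it has the ideal property, and it has Property $P_L$ for every admissible $L$.
\end{proposition}

\begin{proof}
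The first assertion is Proposition \ref{prop:ideals}(a). Fix $L$, and take $\alpha_k$ as in \eqref{eq:alpha}, extended unitally to $A^+$. A compact ideal $M$ of $A^+$ has the form $\gen{(m-\epsilon)_+}$ with $m\in M_+$. Once $\|\alpha_k(m)-m\|<\epsilon$, we have $(\alpha_k(m)-\epsilon)_+\in M$, and so $\alpha_k(M)\subseteq M$. We may therefore assume that $\alpha_k(I)\subseteq I$ for all $k$ and all $I\in L$. By Proposition \ref{prop:ideals}(b), $\gen{\alpha_k(I)}=\gen{p_{k,I}}$ for a projection $p_{k,I}\in I$.

We first show that an equivariant homomorphism $\phi:A\to B=\varinjlim B_n$ has an equivariant lift to $\widehat B$. Let $(\psi_n):A\to\widehat B$ be any lift. Since $\phi(p_{k,I})\in B(I)$, the distance from the projection $\psi_n(p_{k,I})$ to $B_n(I)$ tends to $0$ as $n\to\infty$. So this projection lies in $B_n(I)$ for large $n$. Thus for each $k$ the map $\psi_n\alpha_k$ is equivariant for large $n$. Let $k(n)\to\infty$ slowly enough, and replace finitely many coordinates by $0$. Then $(\psi_n\alpha_{k(n)})$ is an equivariant lift of $\phi$.

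To handle arbitrary classes we enlarge the algebras. Let $B$ be an $L$-algebra. Index $r\times r$ matrices by $X\cup\{*\}$, and put $B(*)=B$. Let $B'\subseteq M_r(B)$ consist of the matrices with $(x,y)$ entry in $B(x)\cap B(y)$. With $e_x$ the diagonal matrix units, put
\[
B^\sharp=B'+\operatorname{span}\{e_x:x\in X\}\subseteq M_r(B^+),\qquad B^\sharp(I)=\gen{e_x:x\subseteq I}.
\]
Then $B'(I):=B'\cap B^\sharp(I)$ equals $B'\cap M_r(B(I))$, and
\[
0\to B'\to B^\sharp\to\C^X\to0
\]
is a split extension of $L$-algebras. The construction is functorial and commutes with inductive limits.

Embedding $\oh_2$ in each $e_x\otimes\oh_\infty$ and using Lemma \ref{lem:seed}, we get a full homomorphism $A\to B^\sharp\otimes\oh_\infty$. By Theorem \ref{thm:gabe}(a), every class into that algebra comes from an equivariant homomorphism. So by the lifting result just proved, $\lambda_*$ is surjective for the system $(B_n^\sharp\otimes\oh_\infty)$.

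Telescopes commute with tensoring by $\oh_\infty$ or $M_r$, and they preserve split extensions. Since $\C\to\oh_\infty$ is a $KK$-equivalence, $\lambda_*$ is surjective for $(B_n^\sharp)$. By split exactness it is surjective for $(B_n')$. Finally, the natural equivariant maps $B\to B'\to M_r(B)$ compose to a corner embedding. So $\lambda_*$ is surjective for $(B_n)$.
\end{proof}

\section{Lifting Lemmas}

The first lemma holds for every separable $A$. It extends \cite[Theorem 3.3]{En}.

\begin{lemma}\label{lem:asym}
Let $\pi:B\to D$ be a surjective homomorphism of unital $C^*$-algebras, and let $\psi:A\to B$ and $\phi:A\to D$ be homomorphisms. Suppose that $(u_t)_{t\ge0}$ is a norm-continuous path of unitaries in $D$ with $u_0=1$ and $\Ad u_t\circ\pi\psi\to\phi$ pointwise. Then there are unitaries $U_k\in B$ such that $\Ad U_k\circ\psi$ converges pointwise to a lift of $\phi$.
\end{lemma}

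\begin{proof}
Let $F\subseteq B$ be finite. Let $(w_t)_{t\in[0,1]}$ be a path of unitaries in $D$ with $w_1=1$ and $\|[w_t,\pi(b)]\|<\epsilon$ for all $b\in F$ and all $t$. We claim that $w_0$ has a unitary lift commuting with $F$ to within $\epsilon$.

Lift the path to a unitary $W\in C([0,1],B)$ with $W(1)=1$. For the claim we may assume $B$ separable. Apply Lemma \ref{lem:theta} with $J=\ker\pi$. For $b\in F$ the commutator $[W,b]$ vanishes at $1$, and lies at distance less than $\epsilon$ from $C_0([0,1),J)\subseteq\ker\Theta$. So $\|[\Theta(W),b]\|<\epsilon$. By (c) of that lemma, the unitary $\Theta(W)$ is represented by a sequence of lifts of $w_0$. The unitary part of a sufficiently late term proves the claim.

Now take increasing finite sets $F_k$ with dense union in $A$. Choose $t_1<t_2<\cdots$, tending to infinity, such that $\|u_t\pi\psi(a)u_t^*-\phi(a)\|<2^{-k}$ for $a\in F_k$ and $t\ge t_k$. For $t_k\le t\le t_{k+1}$, the unitary $u_{t_k}^*u_t$ commutes with $\pi\psi(F_k)$ to within $2^{1-k}$. By the claim, $u_{t_k}^*u_{t_{k+1}}$ has a unitary lift $W_k$ commuting with $\psi(F_k)$ to within $2^{1-k}$. Since $u_0=1$, the unitary $u_{t_1}$ has a unitary lift $U_1$. Put $U_{k+1}=U_kW_k$. Then $U_k\psi(a)U_k^*$ is Cauchy for every $a$, and its limit lifts $\phi(a)$.
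\end{proof}

Theorem \ref{thm:gabe} will give us lifts with values in $E_n\otimes\K$. The rest of this section moves them into $E_n$. We keep the same name for an object in $E_n$ and for its images at later stages. We use freely that $\oh_2$ and $\oh_2^X$ are semiprojective \cite{Bl1}. We also use that membership of a projection in an ideal, and subequivalence of projections, hold at a finite stage once they hold in the limit.

Let $\iota:A\to A\otimes\K$ be the map $a\mapsto a\otimes e_{11}$. For an ideal $N$ of $A$, call a homomorphism $\psi:A\to E_n\otimes\K$ \emph{$N$-bounded} if there is a projection $Q\in E_n\otimes\K$ with
\[
\pi(Q)\in N\otimes\K\qquad\text{and}\qquad\psi(N)\subseteq\gen Q.
\]
For an ideal $I$ of $E_n$, let $\cH(I)$ be the Hilbert $E_n$-module $E_n\oplus(\ell^2\otimes I)$. Then $\K(\cH(I))$ consists of the matrices in $E_n\otimes\K$ whose entries, apart from the $(1,1)$ entry, lie in $I$. If $Q\in E_n$ is a projection and $I\subseteq\gen Q$, then Kasparov's stabilization theorem over $QE_nQ$ gives
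\begin{equation}\label{eq:kas}
(\ell^2\otimes QE_n)\oplus(\ell^2\otimes I)\cong\ell^2\otimes QE_n.
\end{equation}

\begin{lemma}\label{lem:corner}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Suppose that $A/N$ is unital or zero, and that $e\in A$ is a positive contraction lifting its unit. Let $I$ be an ideal of $E_n$, and let $\psi:A\to E_n\otimes\K$ satisfy $\psi(N)\subseteq I\otimes\K$ and $\|\pi\psi(e)-\iota(e)\|<\delta$. Then, after increasing $n$, there is a self-adjoint $H\in E_n\otimes\K$ with $\|H\|<\epsilon$ such that $\Ad e^{iH}\circ\psi$ takes values in $\K(\cH(I))$. If $\pi\psi(e)=\iota(e)$, we can arrange that $\pi(H)=0$.
\end{lemma}

\begin{proof}
Modulo $I\otimes\K$, the image $f$ of $\psi(e)$ is a projection and is a unit for the image of $\psi$. For large $n$ it is within $2\delta$ of its compression to the $(1,1)$ corner. If $\delta$ is small, that compression has a spectral projection $f'$ close to $f$. The unitary part of $f'f+(1-f')(1-f)$ conjugates $f$ to $f'$. For small $\delta$ it has the form $e^{i\bar H}$, with $\bar H$ self-adjoint, $\bar H\in\gen{f-f'}$ and $\|\bar H\|<\epsilon$. Let $H$ be a self-adjoint lift of $\bar H$ with the same norm. If $\pi\psi(e)=\iota(e)$, then $f-f'$ lies in the image of $\ker\pi$, so we can take $H\in\ker\pi$.
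\end{proof}

Fix a dense sequence $(a_j)$ in the unit ball of $A$. For homomorphisms $\theta,\theta':A\to A\otimes\K$ put
\[
d(\theta,\theta')=\inf_v\sup_j2^{-j}\max\bigl\{\|v^*\theta(a_j)v-\theta'(a_j)\|,\ \|v\theta'(a_j)v^*-\theta(a_j)\|\bigr\},
\]
where $v$ runs over the contractions in $A\otimes\K$. This is a pseudometric. Suppose that two sequences $(\theta_k)$ and $(\theta_k')$ define homomorphisms into a subalgebra $D\subseteq(A\otimes\K)_\infty$ that are equivalent as in Theorem \ref{thm:gabe}(b). Multiplying $v_t$ by an approximate unit of $D$ and lifting to sequences of contractions, we see that
\begin{equation}\label{eq:d}
d(\theta_k,\theta'_k)\to0.
\end{equation}

\begin{lemma}\label{lem:approx}
Suppose that $A\in\N$ has the ideal property. Let $F\subseteq A$ be finite and let $\epsilon>0$. There are a rigid ideal $N$ and $\eta>0$ with the following property. If, in a lifting problem, $\psi:A\to E_n\otimes\K$ is $N$-bounded and $d(\pi\psi,\iota)<\eta$, then for some $m$ there is a homomorphism $\phi:A\to E_m$ with $\|\pi\phi(a)-a\|<\epsilon$ for $a\in F$.
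\end{lemma}

\begin{proof}
We may assume that $F$ consists of positive contractions. Let $h\in A$ be a strictly positive contraction, and put $c=h(r-h)_+$. A projection $q\in\overline{cAc}$ satisfies $\|qh\|\le r$. So we can fix $r>0$ so small that $\|qa\|<\epsilon/8$ for all such $q$ and all $a\in F$.

\emph{Choice of $N$.} Take $g\in C_0(0,r)$ equal to $1$ on $[r/3,2r/3]$. By the ideal property there is a compact ideal $K\subseteq\gen c$ with $\|g(h)+K\|<1$. The spectrum of $h$ in $A^+/K$ then misses $[r/3,2r/3]$. Let $M$ be the ideal of $A^+$ generated by $K$ and $(r/2-h)_+$. Since $M/K$ is generated by a projection, $M$ is compact. So $N=M\cap A$ is rigid. We have $N=K+\gen{h(r/2-h)_+}\subseteq\gen c$. Also $h$ is invertible in $A^+/M$, so $A/N$ is unital or zero. Let $e$ be a positive contraction lifting its unit.

\emph{Choice of $\eta$.} If $b$ and $y$ are positive contractions, then
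\[
\|(1-y)^{1/2}b\|\le(2k)^{-1/2}+k\|yby-b\|\qquad(k\ge1).
\]
Hence if $\eta$ is small there is a contraction $v\in A\otimes\K$ for which both $v\pi\psi(a)v^*-\iota(a)$ and $(1-v^*v)^{1/2}\pi\psi(a)$ are as small as we wish for $a\in F\cup\{e\}$. Lift $v$ to a contraction $V$, and conjugate $\psi\oplus0$ by the unitary
\[
\begin{pmatrix}V&-(1-VV^*)^{1/2}\\(1-V^*V)^{1/2}&V^*\end{pmatrix}.
\]
Identify $M_2(\K)$ with $\K$ so that $e_{11}\oplus0=e_{11}$. We obtain an $N$-bounded map, still called $\psi$, with $\pi\psi$ as close to $\iota$ on $F\cup\{e\}$ as we wish. The required $\eta$ does not depend on the lifting problem.

\emph{Construction of $\phi$.} Let $Q'$ be a projection witnessing $N$-boundedness. By \eqref{eq:o2} there is $\gamma:\oh_2\to\overline{cAc}$ with $\gen{\gamma(1)}\otimes\K=\gen{\pi(Q')}$. Increasing $n$, lift $\gamma$ to $E_n$. Let $Q$, $S_1$, $S_2$ be the images under this lift of the unit and the two generators of $\oh_2$. Increasing $n$ again, we have $Q'\in\gen Q\otimes\K$. By Lemma \ref{lem:corner} and a suitable choice of $\eta$, we may now assume that
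\[
\psi(A)\subseteq\K(\cH(\gen Q)),\qquad\|\pi\psi(a)-\iota(a)\|<\epsilon/2\quad(a\in F).
\]

The map $(b_k)\mapsto\sum_{k\ge1}S_2^kS_1b_k$ embeds $\ell^2\otimes QE_n$ isometrically in $S_2E_n$. By \eqref{eq:kas}, $\ell^2\otimes\gen Q$ embeds there too. Left multiplication by the isometry $S=1-Q+S_1$ embeds $E_n$ in the orthogonal complement of $S_2E_n$. Together these give an isometric module map $\cH(\gen Q)\to E_n$, and hence a homomorphism
\[
\beta:\K(\cH(\gen Q))\to\K(E_n)=E_n.
\]
It equals $\Ad S$ on the $(1,1)$ corner and maps $\ker\pi$ into $\ker\pi$. Put $\phi=\beta\psi$, $s=\pi(S)$ and $q=\gamma(1)$. Since $s-1=(s-1)q$, for $a\in F$ we get
\[
\|\pi\phi(a)-a\|\le\|\pi\psi(a)-\iota(a)\|+\|sas^*-a\|<\epsilon/2+4\|qa\|<\epsilon.\qedhere
\]
\end{proof}

If $A/I$ and $A/I'$ are unital, so is $A/(I\cap I')$. An algebra with finitely many ideals therefore has a smallest ideal whose quotient is unital or zero. Below we use two standard facts about separable algebras. Surjections extend to surjections of multiplier algebras \cite[3.12.10]{Pe}, and the multiplier algebra of a stable algebra has norm-connected unitary group \cite{CuH}.

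\begin{lemma}\label{lem:exact}
Let $A\in\N$ have finitely many ideals, and let $N$ be the smallest ideal with $A/N$ unital or zero. Suppose that in every lifting problem $\iota$ has an $N$-bounded lift to some $E_n\otimes\K$. Then $A$ is semiprojective.
\end{lemma}

\begin{proof}
We first make room in $A$. Let $h$ be a strictly positive contraction. For $r>0$, the spectrum of $h$ modulo $\gen{h(r-h)_+}$ misses $(0,r)$, so the quotient by this ideal is unital or zero. Hence $N\subseteq\gen{h(r-h)_+}$. As $N$ is compact, $N\subseteq\gen{g(h)}$ for some $g\ge0$ with compact support in $(0,r)$.

Repeat this with disjoint supports tending to $0$, and use \eqref{eq:o2}. We get a homomorphism $\gamma:\oh_2\otimes\K\to A$ such that the projections $q_j=\gamma(1\otimes e_{jj})$ each generate $N$, and $\|\sum_{j=k}^lq_jh\|\to0$ as $k,l\to\infty$. So $\sum q_j$ converges strictly to a projection $p\in M(A)$.

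Now take a lifting problem. Lift strictly positive elements of $pAp$ and $(1-p)A(1-p)$ to orthogonal positive elements $H_1,H_2\in E$. Since $\oh_2\otimes\K$ is semiprojective \cite[Theorem 4.1]{Bl2}, $\gamma$ lifts to $\overline{H_1E_nH_1}$ for some $n$. Let $Q_j$ be the resulting lift of $q_j$. The hereditary subalgebra of $E_n$ generated by $\sum2^{-j}Q_j+H_2$ maps onto $A$, and it suffices to solve the lifting problem for this subalgebra. In its multiplier algebra $\sum Q_j$ converges strictly. So we may assume that for each $n$ the module
\[
\cM=\ell^2\otimes Q_1E_n
\]
is an orthogonal direct summand of $E_n$.

Let $\psi$ be an $N$-bounded lift of $\iota$. Since $\gen{q_1}=N$, we have $\psi(N)\subseteq\gen{Q_1}\otimes\K$ for large $n$. By Lemma \ref{lem:corner} we may assume that $\psi(A)\subseteq\K(\cH(\gen{Q_1}))$, still with $\pi\psi=\iota$. Then in fact $\psi(A)\subseteq\K(\cH(I))$, where $I=\gen{Q_1}\cap\ker\pi$.

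By \eqref{eq:kas} there is a unitary $V_0:\cM\oplus(\ell^2\otimes I)\to\cM$. Modulo $\ker\pi$ the second summand vanishes, so $V_0$ induces a unitary on $\ell^2\otimes q_1A$, that is, a unitary in $M(q_1Aq_1\otimes\K)$. This lifts to a unitary $U$ on $\cM$. Extend $U^*V_0$ by the identity on the complement of $\cM$ in $E_n$. We obtain a unitary $V:\cH(I)\to E_n$ that induces the identity on $A$. Then $\Ad V\circ\psi:A\to\K(E_n)=E_n$ lifts $\id_A$.
\end{proof}

\section{The Main Theorems}

\begin{theorem}\label{thm:sp}
For a separable, nuclear, $\oh_\infty$-stable $C^*$-algebra $A$ the following are equivalent.
\begin{enumerate}
\item[(a)] $A$ is semiprojective.
\item[(b)] $A$ has finitely many ideals, and its simple subquotients are $KK$-semiprojective.
\item[(c)] $A$ has finitely many ideals, and its simple subquotients are semiprojective.
\end{enumerate}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). Proposition \ref{prop:ideals}(b), with $\alpha=\id_A$, shows that $\cI(A)$ is finite. So each ideal $I$ is generated by a projection $p$. Then $A/I$ is semiprojective, because a partial lift of a homomorphism that kills $p$ will itself kill $p$ at a later stage. Nuclear semiprojective algebras are $KK$-semiprojective \cite[Section 3]{Da}. Applying the five lemma to $0\to I/K\to A/K\to A/I\to0$, we see that every subquotient $I/K$ is $KK$-semiprojective.

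(b)$\Rightarrow$(a). Let $L=\cI(A)$ and fix a lifting problem. By \eqref{eq:o2} there is $\gamma:\oh_2^X\to A\otimes\K$ with $\gen{\gamma(1_x)}=x\otimes\K$ for all $x$. Lift it to $\Gamma:\oh_2^X\to E_n\otimes\K$. For $m\ge n$, make $G_m=E_m\otimes\K$ an $L$-algebra by
\[
G_m(I)=\gen{\Gamma(1_x):x\subseteq I}.
\]
The limit of this system is $A\otimes\K$ with the ideals $I\otimes\K$.

The fibres of $A$ are its simple subquotients. So by Lemma \ref{lem:cont}, the class $[\iota]$ lifts to $KK_L(A,G_m)$ for some $m$. By Lemma \ref{lem:seed} and Theorem \ref{thm:gabe}(a), the lifted class is represented by a full homomorphism $\psi:A\to G_m$. Now $\pi\psi$ and $\iota$ are full and have the same class. By Theorem \ref{thm:gabe}(b), $\Ad u_t\circ\pi\psi\to\iota$ for a path of unitaries in $M(A\otimes\K)$. As the unitary group is connected, we may take $u_0=1$.

Apply Lemma \ref{lem:asym} to $M(G_m)\to M(A\otimes\K)$. We obtain a lift of $\iota$ that is a pointwise limit of unitary conjugates of $\psi$. It maps each ideal $N$ into $G_m(N)$, and so is $N$-bounded, with $Q=\sum_{x\subseteq N}\Gamma(1_x)$. By Lemma \ref{lem:exact}, $A$ is semiprojective.

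(b)$\Leftrightarrow$(c) follows by applying (a)$\Leftrightarrow$(b) to the simple subquotients.
\end{proof}

In particular, within $\N$ semiprojectivity passes to ideals, quotients, extensions and Morita equivalent algebras.

For weak semiprojectivity we must allow infinitely many ideals. The next lemma lets us work with finitely many at a time.

\begin{lemma}\label{lem:small}
Let $A\in\N$ have the ideal property, and let $\eta>0$. There is a finite set $\mathcal F$ of compact ideals such that $d(\iota+\theta,\iota)<\eta$ for every homomorphism $\theta:A\to A\otimes\K$ that has range orthogonal to $\iota(A)$, factors through $a\mapsto a\otimes1\in A\otimes\oh_2$, and satisfies $\theta(I)\subseteq I\otimes\K$ for $I\in\mathcal F$.
\end{lemma}

\begin{proof}
List the compact ideals as $I_j=\gen{p_j}$, with the $p_j$ projections. If the lemma fails, there are maps $\theta_k$ as in the statement, for $\mathcal F=\{I_1,\dots,I_k\}$, with $d(\iota+\theta_k,\iota)\ge\eta$. They define $\theta:A\to(A\otimes\K)_\infty$, which factors through a homomorphism $\tilde\theta$ on $A\otimes\oh_2$.

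By pure infiniteness, $\theta_k(p_j)\precsim\iota(p_j)$ for $k\ge j$. So $\theta(p_j)\precsim\iota(p_j)$ in $(A\otimes\K)_\infty$. Let $D$ be the separable subalgebra generated by $\iota(A)$, the range of $\tilde\theta$, and partial isometries implementing these relations. Take $L=\cI(A)$, and let $D(I)=\gen{\iota(I)}$.

By the ideal property, $\tilde\theta$ is equivariant. Hence $\theta$ is equivariant and has class $0$. So $\iota$ and $\iota+\theta$ are full and have the same class. Theorem \ref{thm:gabe}(b) and \eqref{eq:d} give $d(\iota+\theta_k,\iota)\to0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:wsp}
For a separable, nuclear, $\oh_\infty$-stable $C^*$-algebra $A$ the following are equivalent.
\begin{enumerate}
\item[(a)] $A$ is weakly semiprojective.
\item[(b)] $A$ has the ideal property, and has Property $P_L$ for every admissible $L$.
\item[(c)] $A$ has the ideal property, and every finite set of rigid ideals is contained in an admissible $L$ for which $A$ has Property $P_L$.
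\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{prop:nec} gives (a)$\Rightarrow$(b). Finitely many ideals generate a finite lattice, so (b)$\Rightarrow$(c).

Assume (c). Fix a lifting problem, a finite set $F\subseteq A$, and $\epsilon>0$. Take $N$ and $\eta$ from Lemma \ref{lem:approx}, and take $\mathcal F$ from Lemma \ref{lem:small} for $\eta/2$. Choose an admissible $L\supseteq\mathcal F\cup\{N\}$ with Property $P_L$. It suffices to find an $N$-bounded $\psi$ with $d(\pi\psi,\iota)<\eta$.

\emph{An inductive system of $L$-algebras.} For $x\in X$, choose compact ideals $K_{x,1}\subseteq K_{x,2}\subseteq\cdots$ with dense union in $x$. By \eqref{eq:o2} there are homomorphisms $\gamma_m:\oh_2^X\to A\otimes\K$, with ranges orthogonal to $\iota(A)$, such that $\gen{\gamma_m(1_x)}=K_{x,m}\otimes\K$. Then $\gamma_m(1_x)\precsim\gamma_{m+1}(1_x)$.

Choose $n(1)<n(2)<\cdots$ and lifts $\Gamma_m$ of $\gamma_m$ to $G_m=E_{n(m)}\otimes\K$ so that $\Gamma_m(1_x)\precsim\Gamma_{m+1}(1_x)$ in $G_{m+1}$. With
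\[
G_m(I)=\gen{\Gamma_m(1_x):x\subseteq I},
\]
the $G_m$ form an inductive system of $L$-algebras. Its limit is $A\otimes\K$ with the ideals $I\otimes\K$. By Property $P_L$ there is $y\in KK_L(A,\widehat G)$ with $\lambda_*y=[\iota]$.

\emph{Realizing $y$.} Let $\Gamma=(\Gamma_m):\oh_2^X\to\prod G_m$. In $\prod G_m$ we have $\sigma_m(\Gamma_m(1_x))\precsim\Gamma(1_x)$ for all $m$ and $x$. Let $G$ be the separable subalgebra generated by $\widehat G$, the range of $\Gamma$, and partial isometries implementing these relations. Put
\[
G(I)=\gen{\Gamma(1_x):x\subseteq I}.
\]
The coordinate maps $G\to G_m$ are equivariant. So is the inclusion $\widehat G\to G$, because $\widehat G(I)$ is generated by the projections $\sigma_m(\Gamma_m(1_x))$ with $x\subseteq I$. By Lemma \ref{lem:seed} and Theorem \ref{thm:gabe}(a), the image of $y$ in $KK_L(A,G)$ is the class of a full homomorphism
\[
\Psi=(\psi_m):A\to G.
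\]
Each $\psi_m$ is equivariant, and hence $N$-bounded.

\emph{Comparison with $\iota$.} Applying $\pi$ in each coordinate gives $\rho:G\to(A\otimes\K)_\infty$. Let $D=\rho(G)$ and $D(I)=\rho(G(I))$. On $\widehat G$, the map $\rho$ is $\lambda$ followed by the inclusion of the constant sequences. So $\iota$ is an equivariant map into $D$, and $[\rho\Psi]=[\iota]$ in $KK_L(A,D)$.

By Lemma \ref{lem:seed}, $\rho\Gamma\kappa$ is full and has class $0$. Thus $\rho\Psi$ and $\iota+\rho\Gamma\kappa$ are full and have the same class. Theorem \ref{thm:gabe}(b) and \eqref{eq:d} give
\[
d(\pi\psi_m,\ \iota+\gamma_m\kappa)\to0.
\]
Each $\gamma_m\kappa$ satisfies the hypotheses of Lemma \ref{lem:small}, since $\mathcal F\subseteq L$. So $d(\iota+\gamma_m\kappa,\iota)<\eta/2$ for all $m$. Hence $d(\pi\psi_m,\iota)<\eta$ for large $m$.
\end{proof}

If $A$ has finitely many ideals, only $L=\cI(A)$ needs to be checked. The simple case reads as follows.

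\begin{corollary}
A Kirchberg algebra $A$ is weakly semiprojective if and only if $KK(A,\widehat B)\to KK(A,B)$ is surjective for every inductive system of separable $C^*$-algebras. \qed
\end{corollary}

For $\oh_2$-stable algebras all the $KK$-groups in question vanish, and only the ideal lattice remains.

\begin{corollary}
A separable, nuclear, $\oh_2$-stable $C^*$-algebra is semiprojective if and only if it has finitely many ideals. It is weakly semiprojective if and only if it has the ideal property. \qed
\end{corollary}

\section{Algebras Satisfying the UCT}

Let $L$ be finite, with space $X$. A separable nuclear $C^*$-algebra $C$ over $X$ is of \emph{finite type} if every $C(I)$ satisfies the UCT and has finitely generated $K$-theory. The fibres then have the same two properties. An algebra satisfying the UCT is $KK$-semiprojective if and only if its $K$-theory is finitely generated \cite[Proposition 3.14]{Da}.

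We need three facts from \cite{MN}.
\begin{itemize}
\item $KK(X)$ is a triangulated category.
\item For nuclear algebras over $X$ whose fibres satisfy the UCT, a $KK(X)$-class is invertible if it is invertible on the $K$-theory of each of the distinguished ideals \cite[Section 4]{MN}.
\item Every separable nuclear algebra over $X$ is $KK(X)$-equivalent to an algebra in $\N$ with primitive ideal space $X$ \cite[Theorem 5.3]{MN}.
\end{itemize}

\begin{proposition}\label{prop:uct}
Let $A\in\N$, and suppose that every member of $L$ satisfies the UCT. Then $A$ has Property $P_L$ if and only if it is a direct summand, in $KK(X)$, of a countable direct sum of algebras of finite type.
\end{proposition}

\begin{proof}
Let $C$ be of finite type. By Lemma \ref{lem:cont}, every class from $C$ to $\varinjlim B_n$ comes from some $B_n$, and so lifts to $\widehat B$ by means of $\sigma_n$. Surjectivity of $\lambda_*$ passes to countable direct sums and to direct summands in the first variable. This proves sufficiency.

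For necessity we construct algebras $C_n$ of finite type, classes $g_n\in KK_L(C_n,C_{n+1})$, and classes $f_n\in KK_L(C_n,A)$ with $f_{n+1}g_n=f_n$. We arrange that the induced maps
\[
\varinjlim K_*(C_n(x))\to K_*(x)\qquad(x\in X)
\]
are bijective. Recall that $K_*(C(x))$ is the group of classes from $i_x\C$ and its suspension to $C$. Given $C_n$ and $f_n$, the kernels of $f_n$ on the groups $K_*(C_n(x))$ are finitely generated. Represent generators by one class from a finite direct sum of such objects to $C_n$, and form its cone. Then $f_n$ extends to the cone. Obtain $C_{n+1}$ by adding finitely many further summands of the same kind, mapped to $A$ so as to reach the $n$th element of each countable group $K_*(x)$.

We may replace each $C_n$ by an algebra in $\N$ with primitive ideal space $X$. By \eqref{eq:o2}, Lemma \ref{lem:seed} and Theorem \ref{thm:gabe}(a), the $g_n$ are then classes of equivariant homomorphisms. Let $C$ be the limit of this system. The homomorphism
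\[
\sum_n\sigma_n\otimes e_{nn}:\bigoplus_nC_n\to\widehat C\otimes\K
\]
is invertible on the $K$-theory of each distinguished ideal, since at each finite stage it is given by a triangular matrix with identities on the diagonal. So it is a $KK(X)$-equivalence. Hence there is $\hat f\in KK_L(\widehat C,A)$ with $\hat f\,[\sigma_n]=f_n$ for all $n$.

The inclusion of the $n$th coordinate $C_n$ in $\widehat C$ has class $[\sigma_n]-[\sigma_{n+1}]g_n$. So $\hat f$ vanishes on $\ker\lambda=\bigoplus C_n$, and $\hat f=f[\lambda]$ for some $f\in KK_L(C,A)$. By construction $f$ is invertible on the groups $K_*(C(x))$. By Mayer--Vietoris and induction it is invertible on the $K$-theory of all the distinguished ideals, so it is invertible. Property $P_L$ lifts $f^{-1}$ to $KK_L(A,\widehat C)$, and the lift is a right inverse of $\hat f$. Thus $A$ is a summand of $\widehat C$, which is equivalent to $\bigoplus C_n$.
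\end{proof}

\begin{theorem}\label{thm:uct}
Let $A$ be a separable, nuclear, $\cZ$-stable $C^*$-algebra all of whose ideals satisfy the UCT.
\begin{enumerate}
\item[(a)] $A$ is semiprojective if and only if it has finitely many ideals and its simple subquotients are Kirchberg algebras with finitely generated $K$-theory.
\item[(b)] $A$ is weakly semiprojective if and only if it is $\oh_\infty$-stable, has the ideal property, and for every admissible $L$ is a direct summand, in $KK_L$, of a countable direct sum of algebras of finite type.
\end{enumerate}
\end{theorem}

\begin{proof}
Combine Corollary \ref{cor:Z}, Theorems \ref{thm:sp} and \ref{thm:wsp}, and Proposition \ref{prop:uct}. For sufficiency in (a), note that $\oh_\infty$-stability is preserved by extensions \cite[Theorem 4.3]{TW}.
\end{proof}

For continuous fields of Kirchberg algebras, the criterion involves only the base space and the ordinary $K$-groups. A one-point base gives the theorem of Spielberg and Lin. We use Kulikov's theorem that a subgroup of a direct sum of cyclic groups is again such a sum \cite[Theorem 18.1]{Fu}.

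\begin{corollary}
Let $A\in\N$ be unital or stable, satisfy the UCT, and have Hausdorff primitive ideal space. Then $A$ is weakly semiprojective if and only if $\Prim A$ is totally disconnected and $K_*(A)$ is a direct sum of cyclic groups.
\end{corollary}

\begin{proof}
Here the ideal property is equivalent to total disconnectedness of $\Prim A$. Every member of $\cL(A)$ is a direct summand of $A$, and so satisfies the UCT. If $A$ is weakly semiprojective, Proposition \ref{prop:uct} with $L=\{0,A\}$ embeds $K_*(A)$ in a direct sum of cyclic groups.

Conversely, for admissible $L$ we have $A=\bigoplus_xi_xA_x$, where the fibres $A_x$ are direct summands of $A$. Each $K_*(A_x)$ is a direct sum of cyclic groups. By \cite{RS}, $A_x$ is $KK$-equivalent to a direct sum of commutative algebras with finitely generated $K$-theory. So Proposition \ref{prop:uct} and Theorem \ref{thm:wsp} apply.
\end{proof}

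In general the maps between the $K$-groups matter. The following example shows that, unlike semiprojectivity, weak semiprojectivity is not preserved by extensions within $\N$.

\begin{example}\label{ex}
Let $H=\bigoplus_{n\ge1}\Z/2^n$, and let $T$ be the kernel of a surjection from $H$ onto the Pr\"ufer group $\Z(2^\infty)$. Let $F$ be a countable free abelian group mapping onto $H$. Put $G=T\oplus F$, and let $f:G\to H$ be the sum of the inclusion and this surjection.

By \cite[Proposition 5.4]{Ro1}, every six-term exact sequence of countable abelian groups comes from an essential extension of stable Kirchberg algebras satisfying the UCT. So there is such an extension $0\to I\to A\to A/I\to0$ in which $K_0(I)\to K_0(A)$ is $f$, $K_1(A/I)=\ker f$, and the other three groups are $0$. All six groups are direct sums of cyclic groups. In particular, $I$ and $A/I$ are weakly semiprojective.

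If $A$ were weakly semiprojective, Proposition \ref{prop:uct} would make $f$ a direct summand of a direct sum of homomorphisms between finitely generated groups. The functor sending $f:G\to H$ to $H/f(G_{\mathrm{tor}})$ is additive and commutes with direct sums. So $H/f(G_{\mathrm{tor}})$ would be a direct sum of cyclic groups. But this group is $H/T=\Z(2^\infty)$.
\end{example}

\end{document}
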